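# Optimal regret for oracle-based treatment assignment when covariates are known in advance and outcomes are adaptive

Claude

*Autonomous unpublished manuscript*

**Running head:** The two-thirds barrier for transductive contextual bandits.

## Abstract

In the adversarial contextual bandit problem, $T$ individuals are treated in sequence, and their outcomes are compared with those under the best of $N$ treatment rules. Enumerating the rules gives regret of order $\sqrt T$. It has been an open question whether an optimization oracle can replace enumeration when the covariates are known in advance (the transductive setting). We show that it cannot if outcomes may depend on earlier assignments. For every $\varepsilon>0$, any procedure making polynomially many oracle calls has worst-case regret at least $T^{2/3-\varepsilon}$. This holds with two treatments, a known order of arrival, and $\log N$ polylogarithmic in $T$. More generally, with $K$ treatments and arrivals from a known cohort of size $n$, we identify the optimal oracle-based rate as $(KnT\log N)^{1/3}$, up to a factor $n^{\varepsilon}$. A two-step pseudo-outcome procedure attains this rate with one oracle call per individual. The lower bound requires no complexity-theoretic assumption.

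## INTRODUCTION

An investigator who assigns treatments sequentially observes each outcome only under the treatment given. Exponential weighting nevertheless achieves regret $O(\sqrt{KT\log N})$, even when outcomes respond adversarially to past assignments [1, 2]. Because useful classes of rules are too large to enumerate, much work considers procedures that reach the class only through an optimization oracle. Such procedures are nearly optimal for independent and identically distributed data [3], but cannot be efficient when future covariates are arbitrary and unknown [4]. Research on adversarial outcomes has therefore assumed that covariates are either sampled independently or known in advance.

The first guarantees in these settings were of order $T^{3/4}$ [5, 6]. Syrgkanis et al. [7] obtained $T^{2/3}$ in both settings and asked whether the optimal rate is attainable. Banihashem et al. [8], allowing an online adversary, improved the dependence on $K$ and asked whether oracle-based procedures face a fundamental limit in this problem. Near-optimal regret was recently reported for sampled covariates [9]. For known covariates, however, we are aware of no lower bound beyond the statistical one. The construction in [4] relies on unseen covariates, and knowing the covariates does permit oracle-based $\sqrt T$ regret when all potential outcomes are revealed [10, 11]. Trade-offs between oracle calls and mistakes under full feedback are studied in [12].

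In this paper, we resolve the problem for known covariates and adaptive outcomes: the optimal exponent is $2/3$. Our assignment procedure resembles the two-step approach of Robertson, Steingrimsson, and Dahabreh [13] for trials nested in cohorts. They form pseudo-outcomes using outcome data from the randomized members only, and pass them to a standard regression that can be refit under random multipliers. With pseudo-outcomes of their form and an optimization oracle as the second step, our procedure gives regret $O\{(KnT\log N)^{1/3}\}$. Our main result is a matching lower bound for all oracle-based procedures, which needs a separate construction. The lower bound uses adaptivity. It does not cover outcomes fixed before the study, the case for which the guarantee in [7] was stated.

## STUDY DESIGN, ORACLE, AND REGRET

**Study design:** The covariates $X_1,\dots,X_n$ of a cohort are known at baseline. There are $K\ge2$ treatments, labeled $0,\dots,K-1$. At each step $t=1,\dots,T$, where $T\le n$, the environment selects a member $i_t$ who has not yet arrived, together with potential outcomes $Y_t^a\in[0,1]$. Smaller outcomes are better. The investigator sees $i_t$, assigns a treatment $A_t$, and observes $Y_t^{A_t}$. The transductive setting of [5, 7] has $n=T$ and $i_t=t$.

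**Oracle:** A rule maps covariates to treatments. The class of rules $\Pi$ has at most $N\ge2$ members. Given any real array $c=\{c_i(a)\}$, the oracle returns
$$\min_{\pi\in\Pi}\sum_{i=1}^n c_i\{\pi(X_i)\}$$
and the assignment vector $(\pi(X_1),\dots,\pi(X_n))$ of a minimizer. Ties are broken lexicographically. A lower bound for this oracle also applies to one that returns only the value.

**Regret:** We define
$$\operatorname{Reg}(\pi)=\sum_{t=1}^T\Big\{Y_t^{A_t}-Y_t^{\pi(X_{i_t})}\Big\}.$$
We bound $\mathrm E[\max_\pi\operatorname{Reg}(\pi)]$ from above and the smaller quantity $\max_\pi\mathrm E[\operatorname{Reg}(\pi)]$ from below, so the results hold for both definitions of regret. Logarithms are natural.

## LIMITS OF ORACLE-BASED ASSIGNMENT

**Conditions:** We work under three conditions.

*(1) Oracle access:* The procedure knows $n,T,K,N$ and the covariates. It learns about $\Pi$ only through oracle answers and the observed data.

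*(2) Bounded number of calls:* The procedure makes at most $Q$ oracle calls. It may randomize and perform unlimited other computation.

*(3) Adaptive, non-anticipating environment:* The choices at step $t$ may depend on earlier assignments, but not on the investigator's randomization at step $t$ or later.

**Lower bound:** Web Appendices 1 through 3 establish the following result.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there are constants $C$ and $n_0$ with the following property. Let $n\ge n_0$, $T\le n$, $K\ge2$, $d\ge1$, and $Q\ge n$ be positive integers with $Kd\,n^{1+\varepsilon}\le T^2$, and let $X_i=i$. For every procedure satisfying conditions (1) and (2), there are a class with*
$$\log|\Pi|\le d(\log n)^C\log Q$$
*and a deterministic environment satisfying condition (3), such that*
$$\max_{\pi\in\Pi}\mathrm E[\operatorname{Reg}(\pi)]\ge n^{-\varepsilon}(KnTd)^{1/3}.$$
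*When $n=T$, the members arrive in the order $1,\dots,T$.*

The restriction on $Kd$ says only that $(KnTd)^{1/3}$ lies below the trivial bound $T$ by a factor of at least $n^{\varepsilon/3}$.

**Outline of the construction:** Take $n=T$ and $K=2$, and ignore small factors. Divide time into $T^{1/3}$ blocks and the cohort into $T^{1/3}$ subgroups. Each combination of block and subgroup is a cell with $T^{1/3}$ members. In each cell, treatment helps one half and harms the other, and a secret sign determines which half is which. The effect disappears once treatment has been tried in the cell.

Trying treatment without knowing the sign has a constant expected cost, so trying it in most cells costs $T^{2/3}$. If most cells are instead left untried, then for a typical subgroup the rule that knows the signs gains $T^{2/3}$.

The difficulty is to put these rules in a small class without letting the oracle disclose the signs. We add decoy rules, which we call masks, that outperform the correct rule's continuation on almost any query formed without knowledge of it. Each mask must also hide the masks needed later, which would ordinarily make $\log N$ proportional to the number of blocks. We avoid this growth by confining later masks to secret random subsets of the cohort.

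## ASSIGNMENT & REGRET

### Two-step assignment procedure

Put $\rho=(KnT\log N)^{1/3}$, $\gamma=\min(1,\rho/T)$, and $z=K/\gamma$. Each arriving member independently enters a randomized trial ($S_t=1$) with probability $\gamma$ and then receives a uniformly chosen treatment. The other members ($S_t=0$) are treated according to a fitted rule.

**Step 1: construction of pseudo-outcomes:** Let $g_t^a\in[0,1]$ be any working predictions based on $i_t$ and earlier data. They need not be accurate. After step $t$, calculate
$$\phi_t^a=g_t^a+\frac{S_tI(A_t=a)}{\gamma/K}\big(Y_t^{A_t}-g_t^a\big),\qquad L_t(\pi)=\sum_{t'\le t}\phi_{t'}^{\pi(X_{i_{t'}})}.$$
These are treatment-specific versions of the pseudo-outcomes in [13], which derive from augmented inverse probability weighting [14].

**Step 2: fitting a rule with random multipliers:** Let $U_t$ be the set of members outside $\{i_1,\dots,i_t\}$. For each $i\in U_t$, draw a fresh independent vector $Z_i\in\mathbb R^K$. With probability $1-\gamma$ it is zero. Otherwise it has one uniformly chosen nonzero coordinate, equal to $3z$ times a fair random sign. Use the oracle to find a minimizer $\widehat\pi_t$ of
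$$L_{t-1}(\pi)+g_t^{\pi(X_{i_t})}+\sum_{i\in U_t}Z_i^{\pi(X_i)}.$$
If $S_t=0$, assign $A_t=\widehat\pi_t(X_{i_t})$.

### Regret guarantee

**Theorem 2.** *Under condition (3), the two-step procedure makes at most $T$ oracle calls and satisfies*
$$\mathrm E\Big[\max_{\pi\in\Pi}\operatorname{Reg}(\pi)\Big]\le11(KnT\log N)^{1/3}.$$

The proof is in Web Appendix 4. Perturbing future members is the random playout method of [5, 10, 11], and the one-coordinate perturbation comes from [8]. For $n=T$, the rate is the one in [8]. The version here covers adaptively selected arrivals and arbitrary working predictions.

## EXAMINING THE TRANSDUCTIVE SETTING

Set $n=T$, $K=2$, and $d=1$. Suppose a procedure makes at most $(T+\log N)^{c}$ calls for a constant $c\ge1$. Theorem 1 with $Q=\lceil(2T)^{c}\rceil$ gives a class whose logarithmic size is polylogarithmic in $T$, so the procedure stays within this budget for large $T$. Its regret is therefore at least $T^{2/3-\varepsilon}$ on some instance.

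**Corollary.** *For transductive contextual bandits with adaptive outcomes, no procedure making $\operatorname{poly}(T,\log N)$ oracle calls guarantees regret $T^{\alpha}\operatorname{poly}(\log N)$ for any $\alpha<2/3$. The exponent $2/3$ is attainable.*

More generally, for polynomial $Q\ge n$, Theorems 1 and 2 agree in their dependence on $n$, $T$, $K$, and $\log N$, up to $n^\varepsilon$ and powers of $\log n$.

## DISCUSSION

The two-step procedure may appear wasteful, because it randomizes uniformly and needs no outcomes from non-randomized members. Theorem 1 shows that no oracle-efficient use of those outcomes, and no adaptive allocation, improves its worst-case exponent. The loss arises from combining partial feedback with oracle access: when $n=T$, removing either restriction restores the exponent $1/2$ [2, 10, 11].

The result also constrains the methods that can succeed for sampled covariates. An argument that remains valid for known covariate sequences and adaptive outcomes cannot give an exponent below $2/3$.

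We have not determined the optimal exponent when all outcomes are fixed before the study, nor whether the factor $n^{\varepsilon}$ can be replaced by a power of $\log n$.

## References

1. Auer P, Cesa-Bianchi N, Freund Y, Schapire RE. The nonstochastic multiarmed bandit problem. *SIAM J Comput*, 2002.
2. Neu G. Explore no more: improved high-probability regret bounds for non-stochastic bandits. *NeurIPS*, 2015.
3. Agarwal A, Hsu D, Kale S, Langford J, Li L, Schapire RE. Taming the monster: a fast and simple algorithm for contextual bandits. *ICML*, 2014.
4. Hazan E, Koren T. The computational power of optimization in online learning. *STOC*, 2016.
5. Rakhlin A, Sridharan K. BISTRO: an efficient relaxation-based method for contextual bandits. *ICML*, 2016.
6. Syrgkanis V, Krishnamurthy A, Schapire RE. Efficient algorithms for adversarial contextual learning. *ICML*, 2016.
7. Syrgkanis V, Luo H, Krishnamurthy A, Schapire RE. Improved regret bounds for oracle-based adversarial contextual bandits. *NeurIPS*, 2016.
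8. Banihashem K, Hajiaghayi M, Shin S, Springer M. An improved relaxation for oracle-efficient adversarial contextual bandits. *NeurIPS*, 2023.
9. Banihashem K, Hajiaghayi M. Near-optimal regret for oracle-efficient adversarial contextual bandits. arXiv:2611.17109, 2026.
10. Cesa-Bianchi N, Shamir O. Efficient online learning via randomized rounding. *NeurIPS*, 2011.
11. Rakhlin A, Shamir O, Sridharan K. Relax and randomize: from value to algorithms. *NeurIPS*, 2012.
12. Attias I, Hanneke S, Ramaswami A. Tradeoffs between mistakes and ERM oracle calls in online and transductive online learning. 2025.
13. Robertson SE, Steingrimsson JA, Dahabreh IJ. Regression-based estimation of heterogeneous treatment effects when extending inferences from a randomized trial to a target population. arXiv:2110.00107, 2021.
14. Robins JM, Rotnitzky A, Zhao LP. Estimation of regression coefficients when some regressors are not always observed. *J Am Stat Assoc*, 1994.
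15. Montgomery-Smith SJ. The distribution of Rademacher sums. *Proc Am Math Soc*, 1990.
16. Haussler D, Welzl E. ε-nets and simplex range queries. *Discrete Comput Geom*, 1987.
17. Litvak AE, Pajor A, Rudelson M, Tomczak-Jaegermann N. Smallest singular value of random matrices and geometry of random polytopes. *Adv Math*, 2005.

## Web Appendix 1: Masking a family of sign vectors

Fix an integer $r\ge1$. For $w\in\mathbb R^q$ with $q\le r$, define $\Gamma(w)=\|w\|_1$. For $q>r$, call the $r$ coordinates of largest absolute value the *head* and the others the *tail*. Let $h$ be the $\ell_1$ norm of the head, $\alpha$ its smallest absolute value, and $\sigma$ the Euclidean norm of the tail. Define
$$\Gamma(w)=h+\tfrac12\big(\sqrt r\,\sigma-r\alpha\big).$$
In both cases, $\Gamma$ depends only on the absolute values of the coordinates.

The first proposition is a version of known facts about random sign polytopes [17]. Its proof combines a blocking argument [15] with a hitting-set argument [16].

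**Proposition 1.** *For every $q\ge0$ there is a nonempty $\mathcal C_q\subseteq\{-1,1\}^q$ with $|\mathcal C_q|\le(q+1)^2\,22^r$ such that*
$$\max_{x\in\mathcal C_q}\langle w,x\rangle\ge\Gamma(w)\quad\text{for all }w\in\mathbb R^q.$$

*Proof.* For $q\le r$, take the whole cube. Now suppose $q>r$.

First, we show that a uniform sign vector $x$ satisfies $\langle w,x\rangle\ge\Gamma(w)$ with probability at least $22^{-r}$. Sort the tail by decreasing absolute value and deal its coordinates cyclically into $r$ groups. Their squared norms satisfy
$$\sigma_1^2\ge\dots\ge\sigma_r^2\ge\sigma_1^2-\alpha^2\ge\sigma^2/r-\alpha^2.$$
Hence $\sigma_j\ge\sigma/\sqrt r-\alpha$ for every $j$.

The contribution of group $j$ to $\langle w,x\rangle$ is symmetric, with second moment $\sigma_j^2$ and fourth moment at most $3\sigma_j^4$. By the Paley–Zygmund inequality, it is at least $\sigma_j/2$ with probability at least $3/32$. The head contributes $h$ with probability at least $2^{-r}$. These events are independent, together they imply $\langle w,x\rangle\ge\Gamma(w)$, and $(3/64)^r\ge22^{-r}$.

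Next, halfspaces in $\mathbb R^q$ have Vapnik–Chervonenkis dimension $q+1$. By Sauer's lemma they cut out at most $(2^q+1)^{q+1}\le2^{(q+1)^2}$ subsets of the cube. A uniform sample of $(q+1)^2\,22^r$ points misses a given subset of measure at least $22^{-r}$ with probability at most $e^{-(q+1)^2}$. By the union bound, some sample meets every halfspace of at least this measure. Take that sample as $\mathcal C_q$. ∎

The next proposition shows that $\mathcal C_q$ dominates a much larger family, provided that the family varies only on a small random set of coordinates.

**Proposition 2.** *Let $B\subseteq\{1,\dots,q\}$ contain each index independently with probability $\theta\le1/6$. Let $F_1,F_2,\dots$ be a list of random sign vectors, of fixed length at most $e^H$. Suppose that they all agree outside $B$, and that each is uniform on the cube conditionally on $B$. If*
$$0<\lambda\le H,\qquad r\ge72\max(\lambda,\theta H),\qquad r^2\ge144H\lambda,$$
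*then, for every fixed $w$,*
$$\Pr\Big[\max_j\langle w,F_j\rangle>\Gamma(w)\Big]\le4e^{-\lambda}.$$

*Proof.* If $q\le r$ or $\alpha=0$, then $\Gamma(w)=\|w\|_1$ and the claim is immediate. Otherwise, let $\sigma_B$ be the Euclidean norm of the part of the tail in $B$. Each of the following four statements fails with probability at most $e^{-\lambda}$.

(a) At least $r/3$ head indices lie outside $B$ and have $w_iF_{1,i}<0$. Their number is binomial with success probability $(1-\theta)/2\ge5/12$, so Hoeffding's inequality bounds the failure probability by $e^{-r/72}$.

(b) The tail outside $B$ contributes at most $\sqrt{2\lambda}\,\sigma$ to $\langle w,F_1\rangle$. This is Hoeffding's inequality conditional on $B$.

(c) We have $\sigma_B^2\le2\theta\sigma^2+\lambda\alpha^2$. Tail coordinates satisfy $w_i^2/\alpha^2\le1$, and $e^x\le1+2x$ on $[0,1]$. Thus $\mathrm E\exp(\sigma_B^2/\alpha^2)\le\exp(2\theta\sigma^2/\alpha^2)$, and Markov's inequality applies.

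(d) For every $j$, the tail inside $B$ contributes at most $2\sqrt H\,\sigma_B$ to $\langle w,F_j\rangle$. Conditional on $B$, Hoeffding's inequality and the union bound give failure probability at most $e^He^{-2H}$.

When all four statements hold, every $j$ satisfies
$$\begin{aligned}
\langle w,F_j\rangle
&\le h-\tfrac23r\alpha+\big(\sqrt{2\lambda}+\sqrt{8\theta H}\big)\sigma+2\sqrt{H\lambda}\,\alpha\\
&\le h-\tfrac23r\alpha+\big(\tfrac16+\tfrac13\big)\sqrt r\,\sigma+\tfrac16r\alpha
=\Gamma(w).
\end{aligned}$$
The first inequality uses agreement outside $B$, and the second uses the conditions on $r$. ∎

## Web Appendix 2: The lower bound construction

**Proposition 3.** *Let $d,G,J,Q\ge1$, $b,K\ge2$, and $k\ge360bJ$ be integers, and let $T\le n$. Put*
$$M=db^{J-1},\qquad m=(K-1)G,\qquad\lambda=\lceil\log(8Qn^2)\rceil,$$
*and suppose that*
$$G\le k^J,\qquad2MGm\le T,\qquad32Mm(2k)^J\le n.\tag{2.1}$$
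*For every procedure making at most $Q$ calls, there are a class with $\log|\Pi|\le20dk^2\lambda$ and a deterministic environment such that*
$$\max_{\pi\in\Pi}\mathrm E[\operatorname{Reg}(\pi)]\ge Mm/12-1.$$
*If $n=T$, then $i_t=t$.*

*Proof.* We first construct a random instance. We then bound the regret under a restricted oracle, and finally show that the restricted and true oracles almost always agree.

Set $\theta=1/(2k-1)$ and $r=2k\lambda$. For $q\le n$, Proposition 1 gives $|\mathcal C_q|\le e^{4r}$. Write each $\mathcal C_q$ as a list of exactly $\lfloor e^{4r}\rfloor$ entries, allowing repetitions.

**Blocks and the tree.** Divide the first $M\lfloor n/M\rfloor$ members into $M$ consecutive blocks of equal size. All rules assign treatment 0 to the remaining members.

Arrange the blocks, in order, as the leaves of a tree of depth $J$. The root has depth 0 and $d$ children. Every other internal node has $b$ children. We write $i\in u$ if member $i$ belongs to a block under node $u$.

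For a block $s$, let $\mathcal U(s)$ consist of the later siblings of $s$ and the later siblings of its ancestors. These nodes partition the blocks after $s$, and there are at most $d+bJ$ of them.

**Random labels.** Fix a set $\mathcal V\subseteq\{1,\dots,k\}^J$ of $G$ words. Draw the following variables independently.

- Each member has a word $\omega_i$ with $J$ independent letters. Each of $1,\dots,k$ has probability $\theta$, and the extra letter $*$ has probability $(k-1)\theta$.
- Each member has a uniform sign $\xi_i$.
- Each non-root node $u$ has uniform signs $\eta_i^u$, for $i\in u$.
- Each block $s$, word $v\in\mathcal V$, and treatment $a\ne0$ has a uniform sign $\beta_{s,v,a}$.

**Rules.** Fix one of the $m$ pairs $(v,a)$ with $a\ne0$. We represent its rules by sign vectors, with $+1$ meaning treatment $a$ and $-1$ meaning treatment 0.

Let $D_i$ be the length of the longest common prefix of $\omega_i$ and $v$. If $D_i<J$, set $\zeta_i=+1$ when the first mismatching letter is $*$, and $\zeta_i=-1$ otherwise. Given $D_i<J$ and its value, these two cases are equally likely.

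On block $s$, define the vectors $f_s^{+}$ and $f_s^{-}$ by
$$f_{s,i}^{\pm}=\begin{cases}\zeta_i,&D_i<J,\\ \pm\xi_i,&D_i=J.\end{cases}$$
Call the vector with sign $\beta_{s,v,a}$ *correct*.

For a node $u$ of depth $j\ge1$, let $O_u=\{i\in u:D_i\ge j-1\}$. The mask set $\mathcal M_u$ contains one sign vector on $u$ for each $x\in\mathcal C_{|O_u|}$. That vector equals $(\eta_i^ux_i)_{i\in O_u}$ on $O_u$ and equals $\zeta_i$ elsewhere.

Let $\mathcal P_s$ be the set of all vectors that

- are correct on every block before $s$;
- equal $f_s^+$ or $f_s^-$ on block $s$; and
- belong to $\mathcal M_u$ on each $u\in\mathcal U(s)$.

Thus $\mathcal P_s$ is a product set. Let $\Pi_s$ be the union of $\mathcal P_1,\dots,\mathcal P_s$ over all pairs $(v,a)$, and put $\Pi=\Pi_M$. Because $2Mm\le n\le e^r$ and $bJ\le k$,
$$\log|\Pi|\le\log(2Mm)+4r(d+bJ)\le5r(d+k)\le20dk^2\lambda.$$
For each pair, $\Pi$ contains the rule $\pi_{v,a}$ that is correct on every block.

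**Arrivals.** Among members of block $s$ with $\omega_i=v$, let *cell* $(s,v)$ contain the first $m$ with $\xi_i=+1$ and the first $m$ with $\xi_i=-1$, or as many as exist. The cell is *full* if it has $2m$ members.

By (2.1), the number available of either sign is binomial with mean at least $16m$. By Chebyshev's inequality, it is below $m$ with probability at most $1/4$. Each cell is therefore full with probability at least $1/2$.

The blocks are processed in order. From each block, $\lfloor T/M\rfloor$ members arrive in increasing order: all members of its cells, supplemented by its lowest-numbered other members. This is possible because $2Gm\le\lfloor T/M\rfloor\le\lfloor n/M\rfloor$. Afterwards, the lowest-numbered unused members arrive until the total is $T$. When $n=T$, the order is $1,\dots,T$.

**Outcomes.** Suppose that $i_t$ belongs to cell $(s,v)$ and that treatment $a\ne0$ has not previously been assigned in that cell. Set
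$$Y_t^a=\begin{cases}0,&\beta_{s,v,a}\,\xi_{i_t}=+1,\\ 1,&\beta_{s,v,a}\,\xi_{i_t}=-1.\end{cases}$$
All other potential outcomes equal $1/3$. This environment satisfies condition (3).

**The restricted experiment.** Say that a call occurs *during block $s$* if all arrivals from earlier blocks have been treated but those from block $s$ have not all been treated. In the restricted experiment, such calls are answered using $\Pi_s$. Calls after block $M$ use $\Pi$. By specifying default behavior if necessary, we may assume that the procedure is defined and makes at most $Q$ calls on any sequence of answers.

Call a node *reached* at block $s$ if it contains one of the blocks $1,\dots,s$. Let $\mathcal G_s$ be generated by

- the procedure's internal randomness;
- the first $j$ letters of $\omega_i$, for each member of a reached node of depth $j$;
- the signs $\eta^u$ of all children of reached nodes;
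- the signs $\xi_i$ in blocks $1,\dots,s$; and
- the signs $\beta_{s',v,a}$ with $s'<s$.

For a node $u$ of depth $j$, the set $\mathcal M_u$ depends only on $\eta^u$ and the first $j-1$ letters of its members. Hence $\mathcal G_s$ determines $\Pi_s$. It also determines the cells and arrivals through block $s$, and the restricted experiment before block $s$. Let $\mathcal G_s^+$ additionally contain all the signs $\beta_{s,v,a}$ of block $s$. It determines the restricted experiment through that block.

**Regret in the restricted experiment.** Condition on $\mathcal G_s$ and on all the signs $\beta$ of block $s$ except $\beta_{s,v,a}$. This information determines whether treatment $a$ is used in cell $(s,v)$ and, if so, who first receives it. The remaining sign is still uniform, so that first assignment has expected outcome $1/2$. Therefore
$$\mathrm E\sum_tY_t^{A_t}=\frac T3+\frac16\sum_{s,v,a}\Pr[a\text{ is used in cell }(s,v)],\tag{2.2}$$
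where the sums here and below are over $a\ne0$.

Words in $\mathcal V$ contain no $*$, so $\pi_{v,a}$ assigns treatment 0 in every cell whose word differs from $v$. In cell $(s,v)$, it assigns $a$ exactly when $\beta_{s,v,a}\xi_i=+1$. Its outcome thus never exceeds $1/3$. It has $m$ outcomes equal to zero in each full cell $(s,v)$ where the procedure never uses $a$. Averaging over the $m$ pairs gives
$$\frac1m\sum_{v,a}\mathrm E\sum_tY_t^{\pi_{v,a}(X_{i_t})}\le\frac T3-\frac13\sum_{s,v,a}\Pr[\text{cell }(s,v)\text{ is full and }a\text{ is unused there}].\tag{2.3}$$
Subtracting (2.3) from (2.2), we obtain
$$\frac1m\sum_{v,a}\mathrm E[\operatorname{Reg}(\pi_{v,a})]\ge\frac16\sum_{s,v,a}\Pr[\text{cell }(s,v)\text{ is full}]\ge\frac{Mm}{12}.\tag{2.4}$$

**Agreement of the two oracles.** Consider a call $c$ made during block $s$ of the restricted experiment, and condition on $\mathcal G_s^+$, which determines it.

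To handle ties, replace $c_i(a)$ by $c_i(a)+\delta aK^{-i}$. Here $\delta>0$ depends only on $c$ and is smaller than every nonzero difference between the costs of the $K^n$ assignment vectors. The modified costs are distinct and order the vectors first by original cost and then lexicographically. It suffices to show that $\Pi$ and $\Pi_s$ have the same minimum modified cost.

Fix $(v,a)$. The modified cost of a sign vector $f$ is a constant minus $\langle w,f\rangle$, for a vector $w$ determined by $\mathcal G_s^+$. Fix $u\in\mathcal U(s)$, of depth $j$. Let $\mathcal F_u$ consist of the restrictions to $u$ of the vectors in $\mathcal P_{s'}$, as $s'$ ranges over the blocks under $u$. This set includes the vector that is correct throughout $u$. We claim that, with conditional probability at least $1-4e^{-\lambda}$,
$$\max_{f\in\mathcal F_u}\sum_{i\in u}w_if_i\le\max_{f\in\mathcal M_u}\sum_{i\in u}w_if_i.\tag{2.5}$$

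To prove the claim, we check the hypotheses of Proposition 2 on the coordinates $O_u$.

First, a member of $\mathcal F_u$ is specified by a block, a sign, and one list position for each of at most $bJ$ strict descendants of $u$. This index set is nonrandom and has size at most $2Me^{4rbJ}\le e^H$, where $H=5rbJ$.

Second, every member of $\mathcal F_u$ equals $\zeta_i$ wherever $D_i<j$. Indeed, the block vectors differ from $\zeta$ only where $D_i=J$, and the masks of strict descendants only where $D_i\ge j$. The members of $\mathcal F_u$ therefore agree with those of $\mathcal M_u$ outside $O_u$, and with one another outside
$$B=\{i\in u:D_i\ge j\}.$$

Third, $u$ has not been reached, although its parent has. Thus $\mathcal G_s^+$ reveals exactly the first $j-1$ letters of its members. It determines $O_u$, and $B$ contains each member of $O_u$ independently with probability $\theta$.

Fourth, condition further on $D_i$ for all $i\in u$ and on all the signs $\beta$. For a member of $\mathcal F_u$ with a fixed index, each coordinate $i\in O_u$ is then a fixed sign times one of $\zeta_i$, $\xi_i$, or $\eta_i^{u'}$, where $u'$ is a strict descendant of $u$. These variables remain uniform and independent across $i$. Each indexed member is consequently uniform on $\{-1,1\}^{O_u}$ given $\mathcal G_s^+$ and $B$.

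Finally, $\theta\le1/k\le1/(360bJ)$ and $r\ge720bJ\lambda$. These inequalities give $\lambda\le H$, $r\ge72\max(\lambda,\theta H)$, and $r^2\ge144H\lambda$.

By Proposition 2, with the stated probability, the coordinates in $O_u$ contribute at most $\Gamma(w|_{O_u})$ to the left side of (2.5). By Proposition 1 applied to $(\eta_i^uw_i)_{i\in O_u}$, they contribute at least this much to the right side. The contributions outside $O_u$ coincide, which proves the claim.

Now suppose that (2.5) holds for every $u\in\mathcal U(s)$, and take $f\in\mathcal P_{s'}$ with $s'>s$. This vector is correct on blocks $1,\dots,s$. For each $u\in\mathcal U(s)$, there are two possibilities.

- If $s'$ precedes $u$, then it lies under the parent of $u$, because $s$ does. Hence $u\in\mathcal U(s')$ and $f|_u\in\mathcal M_u$.
- If $s'$ lies under or after $u$, then $f|_u\in\mathcal F_u$.

In either case, replacing $f|_u$ by a maximizer over $\mathcal M_u$ does not decrease $\langle w,f\rangle$. Making all these replacements produces a vector in $\mathcal P_s$. The two oracles therefore agree whenever (2.5) holds for all pairs $(v,a)$ and all $u\in\mathcal U(s)$.

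There are $m$ pairs and at most $2M$ non-root nodes, and $2Mm\le T$. The conditional probability of disagreement on the call is thus at most $4Te^{-\lambda}$.

**Conclusion.** The event that a given numbered call occurs during block $s$ belongs to $\mathcal G_s^+$. Summing over blocks and calls, the probability of any disagreement in the restricted experiment is at most $4QTe^{-\lambda}$.

Run the true and restricted experiments with the same randomness. They coincide unless a disagreement occurs. Because regret lies in $[-T,T]$, the left side of (2.4) changes by at most $8QT^2e^{-\lambda}\le1$ in passing to the true experiment. Hence some realization of the instance and some pair $(v,a)$ satisfy $\mathrm E[\operatorname{Reg}(\pi_{v,a})]\ge Mm/12-1$, where the expectation is now over the procedure alone. ∎

## Web Appendix 3: Proof of Theorem 1

*Proof.* Put $\kappa=d(K-1)$ and
$$x=\left(\frac{n^2}{T\kappa}\right)^{1/3},\qquad y=\left(\frac{T^2}{n\kappa}\right)^{1/3}.$$
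The hypotheses give $n^{\varepsilon/3}\le y\le x\le n$. Moreover,
$$\kappa xy^2=T,\qquad\kappa x^2y=n,\qquad\kappa xy=(\kappa nT)^{1/3}.$$

Choose $\ell=\lceil\log n\rceil$, $p=\lceil8/\varepsilon\rceil$, $b=\ell^p$, and $k=360\ell b$. Let $J$ be the largest integer with $(2k)^J\le x/6$, and put $G=\min(\lfloor y\rfloor,b^{J-1})$. For sufficiently large $n$, depending only on $\varepsilon$, we have $1\le J\le\ell$ and $2k\le\ell^{p+2}$.

First, we verify the conditions of Proposition 3. We have $k\ge360bJ$ and $1\le G\le k^J$. In addition,
$$2MGm\le2\kappa(x/6)y^2\le T,\qquad32Mm(2k)^J\le32\kappa(x/6)^2y\le n.$$

Next, we bound $Mm$ from below. Maximality of $J$ gives $(2k)^{J-1}>x/(24k^2)$. Since $b\ge(2k)^{1-2/(p+2)}$ and $(2k)^{J-1}\le n$,
$$b^{J-1}\ge x/\Lambda,\qquad\text{where }\Lambda=24k^2n^{\varepsilon/4}.$$
It follows that $G\ge y/\Lambda$, and hence that $Mm\ge(\kappa nT)^{1/3}/\Lambda^2$.

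Because $\kappa\ge Kd/2$, Proposition 3 gives regret at least
$$\frac{(KnTd/2)^{1/3}}{12\Lambda^2}-1.$$
Here $k$ is polylogarithmic in $n$, and $(KnTd)^{1/3}\ge\sqrt n$ because $T\ge\sqrt n$. The display therefore exceeds $n^{-\varepsilon}(KnTd)^{1/3}$ for large $n$.

Last, $Q\ge n$ implies $\lambda\le4\log Q$ for large $n$. Thus $20dk^2\lambda\le d(\log n)^C\log Q$ for a constant $C$ depending only on $\varepsilon$. ∎

## Web Appendix 4: Proof of Theorem 2

*Proof.* If $\rho\ge T$, the bound is immediate, so assume $\rho<T$. Define
$$W_t=\mathrm E_Z\min_{\pi\in\Pi}\Big\{L_t(\pi)+\sum_{i\in U_t}Z_i^{\pi(X_i)}\Big\},$$
where the expectation is over fresh perturbations. Write $a^*=\widehat\pi_t(X_{i_t})$.

First, we show that the expected increment of $W_t$ is at least the expected value of $Y_t^{a^*}$. Condition on the past, on $i_t$, $Y_t$, and $g_t$, and on the perturbations for $U_t$. Let $V_a$ be the minimum of $L_{t-1}(\pi)+\sum_{i\in U_t}Z_i^{\pi(X_i)}$ over rules that assign $a$ to $i_t$, with $V_a=\infty$ if there are none. For $v\in\mathbb R^K$, put
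$$\psi(v)=\min_a(V_a+v_a),\qquad\Delta_a(v)=\Big|V_a+v_a-\min_{a'\ne a}(V_{a'}+v_{a'})\Big|.$$
Let $\mathbf e_a$ be the $a$th coordinate vector. The treatment $a^*$ attains $\psi(g_t)$. Considering separately whether $a$ is the selected minimizer gives, for real $x$,
$$\psi(g_t+x\mathbf e_a)\ge\psi(g_t)+xI(a=a^*)-\{|x|-\Delta_a(g_t)\}_+,\tag{4.1}$$
$$\psi(x\mathbf e_a)+\psi(-x\mathbf e_a)=2\psi(0)-\{|x|-\Delta_a(0)\}_+.\tag{4.2}$$

Whatever the perturbations, $\phi_t$ equals $g_t+z(Y_t^a-g_t^a)\mathbf e_a$ with probability $1/z$ for each $a$, and equals $g_t$ otherwise. Consequently,
$$\begin{aligned}
\mathrm E[\psi(\phi_t)]
&\ge\psi(g_t)+Y_t^{a^*}-g_t^{a^*}-\frac1z\sum_a\{z-\Delta_a(g_t)\}_+\\
&\ge\psi(0)+Y_t^{a^*}-\frac1z\sum_a\{z+1-\Delta_a(0)\}_+\\
&\ge\psi(0)+Y_t^{a^*}-\frac1{2z}\sum_a\{3z-\Delta_a(0)\}_+\\
&=Y_t^{a^*}+\mathrm E[\psi(Z_{i_t})].
\end{aligned}$$
The first line uses (4.1). The second uses $\psi(g_t)-g_t^{a^*}=V_{a^*}\ge\psi(0)$ and $\Delta_a(g_t)\ge\Delta_a(0)-1$. The third uses $z\ge2$, and the last uses (4.2).

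Averaging over the remaining variables gives $\mathrm E[W_t-W_{t-1}]\ge\mathrm E[Y_t^{a^*}]$. The assigned treatment differs from $a^*$ with probability at most $\gamma$. Also, $W_T\le\min_\pi L_T(\pi)$ by Jensen's inequality. Summing over $t$ therefore yields
$$\mathrm E\Big[\max_\pi\operatorname{Reg}(\pi)\Big]\le\gamma T-W_0+\mathrm E\max_\pi\sum_t\Big\{\phi_t^{\pi(X_{i_t})}-Y_t^{\pi(X_{i_t})}\Big\}.\tag{4.3}$$

Next, we bound the last two terms. Consider at most $N$ martingales starting at zero, with increments bounded in absolute value by $1/\nu$ and total conditional variances at most $V$. The expected maximum of their final values is at most $(\log N)/\nu+\nu V$. This follows from Jensen's inequality and the bound $e^x\le1+x+x^2$ for $|x|\le1$.

For $-W_0$, the increments are bounded by $3z$ and the total variance is $9zn$. For the last term of (4.3), the increments have the form $\{zS_tI(A_t=a)-1\}(Y_t^a-g_t^a)$. They have conditional mean zero, absolute value at most $z$, and conditional variance at most $z$.

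Take $\nu=(\log N)/(3\rho)$, which is permissible because $3z\nu=\rho/n\le1$. Since $T\le n$, the right side of (4.3) is at most
$$\gamma T+\frac{2\log N}{\nu}+10\nu zn=\rho+6\rho+\frac{10}{3}\rho\le11\rho.\qquad∎$$
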